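\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OC}{\mathit{OC}}
\newcommand{\CO}{\mathit{CO}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HH}{\mathit{HH}}

\begin{document}
\title{Fukaya categories of compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A proof of Homological Mirror Symmetry for a closed symplectic manifold $M$ usually has two parts. One computes the Floer theory of finitely many Lagrangians, and one shows that they account for the whole Fukaya category $\F(M)$. The second part makes sense even when no mirror is known. It is closely tied to Kontsevich's conjecture \cite{kontsevich} that the Hochschild cohomology of $\F(M)$ is the quantum cohomology of $M$. Abouzaid \cite{abouzaid10} gave a criterion for a collection of Lagrangians to split-generate, and a collection satisfying it also proves the conjecture \cite{ganatra13,ganatra16,afooo}. The difficulty lies in finding one.

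Among varieties of general type, the basic example is the genus two curve, treated by Seidel \cite{seidel11} (see \cite{efimov,auroux-smith} for higher genus). His generation argument rests on a relation between Dehn twists, hence on the fact that the curve can degenerate. Other known methods use a maximal degeneration, a known mirror, a Hamiltonian group action, or a splitting of quantum cohomology \cite{perutz-sheridan,ganatra16,evans-lekili,sheridan16}. None of these is available for the most direct analogues of hyperbolic curves, which are the compact irreducible quotients of higher-dimensional bounded symmetric domains. Those varieties are rigid, contain no Lagrangian spheres, and to our knowledge have no proposed mirror. In the arithmetic case, however, they have many Hecke correspondences. We will show that these can take the place of degenerations.

Let $X$ be a bounded symmetric domain of complex dimension $n$, with its Bergman metric, and $G$ the identity component of its isometry group. Let $\Gamma\subset G$ be a torsion-free cocompact arithmetic lattice, not necessarily a congruence subgroup, and put $M=\Gamma\backslash X$. The category $\F(M)$ is $\Z/2$-graded and defined over an arbitrary field $\K$. Its objects are closed immersed Lagrangians which are balanced in the sense of \cite{seidel11}, and whose lifts to $X$ are embedded and exact. They carry orientations and, unless $\K$ has characteristic two, {\em Spin} structures. Details are in Section \ref{sec:fukaya}.

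Take $g\in G$ in the commensurator of $\Gamma$, and a finite index subgroup $\Gamma'\subset\Gamma\cap g^{-1}\Gamma g$. The associated {\em Hecke correspondence} is $\Lambda=\Gamma'\backslash X$, with the finite coverings $p_1,p_2:\Lambda\to M$ induced by $x\mapsto x$ and $x\mapsto gx$. For an object $K$, let $T_\Lambda K$ be the pullback of $K$ by $p_1$, mapped to $M$ by $p_2$. Its connected components are again objects.

\begin{theorem}\label{th:main}
There are Hecke correspondences $\Lambda_1,\dots,\Lambda_r$ such that, for every object $K$ of $\F(M)$, the components of $T_{\Lambda_1}K,\dots,T_{\Lambda_r}K$ split-generate $\F(M)$. If there is at least one object, then $\F(M)$ is homologically smooth and proper, and the open-closed and closed-open maps
\begin{equation}\label{eq:occo}
\HH_*(\F(M))\xrightarrow{\ \OC\ }H^{*+n}(M;\K)\xrightarrow{\ \CO\ }\HH^{*+n}(\F(M))
\end{equation}
are isomorphisms.
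\end{theorem}

Thus Kontsevich's conjecture holds for $\F(M)$ if and only if that category is nonempty.

\begin{theorem}\label{th:existence}
$\F(M)$ is nonempty, so that all conclusions of Theorem \ref{th:main} hold, in each of the following cases:
\begin{itemize}
\item[(i)] $M$ contains a closed immersed totally geodesic Lagrangian which is {\em Spin} (the last condition can be dropped in characteristic two);
\item[(ii)] $X$ is a polydisc;
\item[(iii)] $\Gamma$ is defined by a Hermitian form of signature $(n,1)$ over a CM field, or by a quadratic form of signature $(n,2)$ over a totally real field, the form being definite at the other archimedean places;
\item[(iv)] $n\le 2$.
\end{itemize}
\end{theorem}

For instance, fake projective planes are arithmetic ball quotients (see \cite{prasad-yeung}). In characteristic zero, each of them therefore has a smooth and proper Fukaya category, with Hochschild cohomology $\K[x]/x^3$. A more geometric consequence of Theorem \ref{th:main} is that for any two objects $K$ and $K'$, one of the groups $\HF^*(T_{\Lambda_i}K,K')$ is nonzero. For curves and their products, finite generation and \eqref{eq:occo} follow from the work cited above. We know of no such result in the literature for an irreducible quotient of dimension $n>1$.

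Several questions remain open. We do not compute the $A_\infty$-algebra of the generators, and do not know whether it ever comes from a Landau-Ginzburg model in the rigid cases. We also do not know whether objects always exist when $n\ge3$, for example if $\Gamma$ comes from a division algebra of odd degree. Finally, the argument does not apply to non-arithmetic ball quotients.

\section{Overview}

We use the convention that a finite collection of objects is identified with its total $A_\infty$-algebra $\A$. This algebra is finite-dimensional. It is called {\em smooth} if it is perfect as a bimodule over itself. By a variant of Ganatra's automatic generation theorem \cite{ganatra16}, any nonempty smooth $\A$ split-generates and makes \eqref{eq:occo} into isomorphisms. This is explained in Section \ref{sec:fukaya}.

The first step, in Section \ref{sec:descent}, shows that Abouzaid's criterion can be checked on the universal cover. Let $E=\K^\Gamma$ be the module of all functions on $\Gamma$. Homology of $M$ with coefficients in $E$ is locally finite homology of $X$. We prove that if the open-closed map with these coefficients hits the fundamental class $[X]$, then $\A$ is smooth. The reason is that $\Gamma$ has finite cohomological dimension. The algebra is a nilpotence argument of the kind found in \cite{rouquier,mathew}. Local systems of infinite rank were used in Floer theory, for other purposes, by Damian \cite{damian} and Abouzaid \cite{abouzaid12}.

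The second step constructs the required Hochschild cycle. We triangulate $X$ and attach a Lagrangian to each vertex, so that along each simplex the Lagrangians are in {\em positive} position. The model is a sequence of graphs of $df_i$ with $f_i-f_j$ strictly convex for $i<j$, which in mirror symmetry corresponds to a sequence of increasingly ample line bundles \cite{kontsevich-soibelman}. Each simplex then gives a Hochschild chain, much as in the comparison of simplicial and Hochschild cohomology \cite{gerstenhaber-schack}. These chains live on $X$, and projection to $M$ does not commute with the differential. We correct this by replacing each Lagrangian with a finite cover. The outcome is a general criterion, Theorem \ref{th:criterion}, proved in Sections \ref{sec:positive}--\ref{sec:covers}.

In Section \ref{sec:geodesic} we verify the criterion for the Hecke translates of a totally geodesic Lagrangian. The construction follows a uniformly continuous field of Lagrangian planes on $X$. No such field is $\Gamma$-invariant, since $c_1(M)$ is not torsion, and this is why the first step is needed.

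The manifold $M$ need not contain a totally geodesic Lagrangian, but $M^-\times M$ always does, namely the diagonal (the superscript reverses the symplectic form). Hence Hecke correspondences split-generate the Fukaya category of that product. Section \ref{sec:hecke} deduces Theorem \ref{th:main} from this. Theorem \ref{th:existence} is proved in Section \ref{sec:existence}, where the two-dimensional ball is handled using the surface subgroups of Kahn, Labourie and Mozes \cite{klm}.

\section{The Fukaya category}\label{sec:fukaya}

In Sections \ref{sec:fukaya}--\ref{sec:covers}, $M$ can be any closed connected symplectic $2n$-manifold with contractible universal cover $X$, such that $[\omega]$ is a real multiple of $c_1(M)$. Write $\Gamma$ for the covering group. On the unit circle bundle of the complex line bundle $\det TM$, fix a one-form $\theta$ such that $d\theta$ is the pullback of $\omega$. In the locally symmetric case the metric is K\"ahler-Einstein, and we take $\theta$ to be the appropriate multiple of the connection form.

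A totally real immersion $f:L\to M$ of an oriented $n$-manifold has a tautological lift to the circle bundle. Let $\eta_f$ be the pullback of $\theta$, so that $d\eta_f=f^*\omega$. We call $f$ {\em balanced} if $\eta_f$ is exact, which forces it to be Lagrangian. In the locally symmetric case, totally geodesic Lagrangians have $\eta_f=0$.

A {\em lift} of $L$ is a connected component $P$ of $L\times_MX$, and $\Gamma_P\subset\Gamma$ denotes its stabilizer. If $L$ is closed, lifts map properly to $X$, and only finitely many meet a given compact set. An object of $\F(M)$ is a balanced immersion of a closed connected oriented manifold with a {\em Spin} structure, each of whose lifts embeds in $X$ as an exact Lagrangian submanifold. Any connected finite cover of an object is again an object. In Section \ref{sec:hecke} we will need the standard variant in which one fixes an oriented background vector bundle $B\to M$, and uses {\em Spin} structures on $TL\oplus f^*B$. This only affects signs, and is allowed throughout.

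We define the $A_\infty$-structure by domain-dependent perturbations as in \cite{seidel08}, with the endpoints of chords and the boundaries of curves lifted to the manifolds $L$. The classical theory applies, for two reasons. First, each curve lifts locally to $X$, where the boundary conditions are embedded and exact. The local analysis is therefore the usual one, and there are no sphere or disc bubbles. Second, take two curves with the same domain and asymptotics, and glue them topologically along their ends. By Stokes' theorem and the balancing condition, the difference of their topological energies is a fixed multiple of the difference of their indices (compare \cite[Section 7]{seidel11}). Hence:
\begin{equation}\label{eq:finite}
\text{each operation, on given input chords, counts finitely many curves.}
\end{equation}

We will use the following standard properties, for a finite collection $\A$. They are proved in \cite{abouzaid10,ritter-smith,sheridan16} and \cite[Section 4 and Appendix B]{ganatra16} for embedded Lagrangians in exact or monotone situations. By the two observations above, the same proofs apply here. Note that the quantum product on $H^*(M;\K)$ is the cup product.
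\begin{itemize}
\item[(F1)] $\HF^*(L,L)$ contains $H^*(L;\K)$ as a summand, on which $\OC$ is pushforward. The product, followed by $\OC$ and integration over $M$, is a perfect pairing between $\HF^*(L,L')$ and $\HF^{n-*}(L',L)$.
\item[(F2)] $\OC:\HH_*(\A)\to H^{*+n}(M;\K)$ is a map of $H^*(M;\K)$-modules, and $\CO$ is identified with its linear dual.
\item[(F3)] Up to sign, $\OC$ takes the Mukai pairing on $\HH_*(\A)$ to the intersection pairing.
\item[(F4)] If $1\in\OC(\HH_*(\A))$, then $\A$ split-generates $\F(M)$.
\end{itemize}
Two further standard tools, the Cardy relation and the K\"unneth theorem, are stated where they are needed.

\begin{lemma}\label{th:automatic}
Suppose that $\A$ is nonempty and smooth. Then it split-generates $\F(M)$, and the maps \eqref{eq:occo} are isomorphisms.
\end{lemma}

\proof The Mukai pairing of a smooth and proper algebra is nondegenerate \cite{shklyarov}, so $\OC$ is injective on $\HH_*(\A)$ by (F3). By (F1), some $a$ maps to the class of a point. Choose $a'$ pairing nontrivially with $a$. Then $\OC(a')$ has nonzero component in $H^0(M;\K)$, hence is invertible. By (F2), $\OC$ is onto and $\CO$ is an isomorphism. Now apply (F4) and Morita invariance. \qed

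There is also a version of the theory on $X$, using the pulled back perturbation data. For lifts $P$ and $P'$, let $\CF^*(P,P')$ consist of {\em finite} linear combinations of chords in $X$ from $P$ to $P'$. Counting lifts of discs gives $\Gamma$-equivariant $A_\infty$-operations, without units. It also gives an equivariant open-closed map to $C_*(X)$, the complex of finite Morse chains. Continuation maps and the other usual comparison maps lift in the same way. In particular, $\HF^*(P,P)\cong H^*_c(P;\K)\cong H_{n-*}(P;\K)$, and on this group $\OC$ is pushforward. Write $\epsilon:C_*(X)\to\K$ for the augmentation, and $t=\epsilon\circ\OC$. Then
\begin{equation}\label{eq:trace}
t:\CF^{*+n}(P,P)\longrightarrow\K\quad\text{is a quasi-isomorphism if $P$ is contractible.}
\end{equation}

\section{Descent from the universal cover}\label{sec:descent}

Fix a finite collection $\A$. We identify $\K\Gamma$-modules $F$, of any dimension, with local systems on $M$. Each gives an $\A$-bimodule $\A_F$, obtained from the diagonal bimodule by attaching to every chord the space of flat sections of $F$ along it. The structure maps use parallel transport across the disc, from the distinguished input to the output. Parallel transport to the interior marked point similarly defines
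\[
\OC_F:\HH_*(\A,\A_F)\longrightarrow H_*(M;F)=H_*(C_*(X)\otimes_\Gamma F).
\]
By \eqref{eq:finite}, there is no issue of convergence.

Let $E=\K^\Gamma$, and let $j:\K\to E$ be the inclusion of the constants. Then $C_*(X)\otimes_\Gamma E$ is the complex of locally finite chains on $X$, and $j_*[M]=[X]$.

\begin{proposition}\label{th:descent}
If $[X]$ lies in the image of $\OC_E$, then $\A$ is smooth.
\end{proposition}

Let $\D$ be the derived category of all cohomologically unital $\A$-bimodules. Let $\T\subset\D$ be the thick subcategory generated by the bimodules $\N\otimes_\K\A$, where $\N$ is an arbitrary left module.

\begin{lemma}\label{th:cardy}
Under the assumption of Proposition \ref{th:descent}, the map $j_*:\A_F\to\A_{F\otimes E}$ factors through an object of $\T$, for every $F$.
\end{lemma}

\proof We use the generalized Cardy relation (\cite[Theorem 1.4]{ganatra13}; see \cite[Section 5.6]{sheridan25} for closed manifolds). It says that for a Hochschild cycle $a$, the bimodule map $\CO(\OC(a)):\A\to\A$ is homotopic, up to sign, to a composition
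\begin{equation}\label{eq:cardy}
\A\xrightarrow{\ \delta_a\ }\A\otimes_\A\A\xrightarrow{\ \mu\ }\A.
\end{equation}
Here the middle term is the bar construction, and $\mu$ is multiplication. We recall the surfaces involved, in order to insert coefficients.

Take the annuli $\{1\le|z|\le R\}$, for $1<R<\infty$. Put the distinguished entry $a_0$ of $a$ at $1$, the distinguished input $c$ of the bimodule map at $R$, and the output at $-R$. The other entries of $a$ move on the inner circle, and the other inputs on the outer one. As $R\to\infty$, the annulus breaks into two discs joined at an interior point. After inserting a gradient flow line there, this end gives $\CO(\OC(a))$. As $R\to1$, it breaks into two discs joined at two boundary points $y_\pm$. The disc containing $a_0$ and $c$ has outputs $y_\pm$ and defines $\delta_a$. Its value is a sum of words $y_+\otimes a_q\otimes\cdots\otimes a_p\otimes y_-$, whose middle part consists of the entries of $a$ not lying on that disc. The other disc defines $\mu$.

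Now let $a_0$ carry a coefficient in $E$, and $c$ one in $F$. Transport the first radially from $1$ to $R$. Then transport both to $-R$, along that half of the outer circle which passes through $y_+$ in the limit. These paths extend continuously to the broken surfaces, and on a disc the choice of path is immaterial. The resulting linear map is constant along each one-dimensional moduli space. Therefore the same cobordisms show that, for a cycle $a$ with coefficients in $\A_E$, the map $\CO(\OC_E(a)):\A_F\to\A_{F\otimes E}$ is homotopic, up to sign, to
\[
\A_F\xrightarrow{\ \delta_a\ }\A_{F\otimes E}\otimes_\A\A\xrightarrow{\ \mu\ }\A_{F\otimes E}.
\]

Since $a$ is a finite sum of words, $\delta_a$ lands in a sub-bimodule of bounded bar length. Filtering it by length gives finitely many quotients, each a sum of tensor products of a left module with a Yoneda right module. It therefore belongs to $\T$. Finally, choose $a$ with $\OC_E[a]=j_*[M]$. Then $\CO(\OC_E(a))$ is homotopic to $j_*\circ\CO([M])$. The endomorphism $\CO([M])$ of $\A_F$ is invertible in $\D$, because its linear term is a continuation map. \qed

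\begin{lemma}\label{th:ghost}
If the diagonal bimodule lies in $\T$, then $\A$ is smooth.
\end{lemma}

\proof Replace $\A$ by a quasi-isomorphic unital dg algebra. Let $q:\A\to Q$ be the map to the cone of the multiplication $\A\otimes_\K\A\to\A$. Consider the bimodules $\M$ for which
\[
\mathrm{id}\otimes q^{\otimes m}:\M\longrightarrow\M\otimes_\A Q^{\otimes m}
\]
vanishes in $\D$ for some $m$, where tensor powers are taken over $\A$. They form a thick subcategory, since in an exact triangle the sum of the exponents for two terms serves for the third. Multiplication splits as a map of right modules, so $q$ vanishes as such a map. Hence $\N\otimes_\K\A$ has the property with $m=1$, and all objects of $\T$ have it.

It follows that $q^{\otimes m}=0$ for some $m$, so $\A$ is a summand of the fibre of $q^{\otimes m}$. That fibre is an iterated extension of the bimodules $Q^{\otimes i}\otimes_\K\A$ for $i<m$. Since $\A$ has finite-dimensional cohomology, $Q$ and its tensor powers are perfect as left modules. Thus each $Q^{\otimes i}\otimes_\K\A$ is a perfect bimodule. \qed

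We now prove Proposition \ref{th:descent}. The functor $F\mapsto\A_F$ is exact. By taking total complexes, it induces a triangulated functor $\Psi:D^b(\K\Gamma\text{-Mod})\to\D/\T$. Put $F_i=(E/\K)^{\otimes i}$, so that there are exact sequences
\[
0\longrightarrow F_i\longrightarrow F_i\otimes E\longrightarrow F_{i+1}\longrightarrow0.
\]
By Lemma \ref{th:cardy}, $\Psi$ kills the first map in each of them. It therefore takes each connecting morphism $F_{i+1}[-1]\to F_i$ to a split epimorphism. The same holds for the composition $F_m[-m]\to F_0=\K$. For $m>2n$, that composition lies in
\[
\mathrm{Ext}^m_{\K\Gamma}(F_m,\K)=H^m(M;\mathrm{Hom}_\K(F_m,\K))=0,
\]
where we have used that $M$ is aspherical. Hence $\Psi(\K)=0$. This means that $\A\in\T$, and Lemma \ref{th:ghost} completes the proof.

\section{Positive configurations}\label{sec:positive}

Let $(P_0,\dots,P_d)$ be an ordered tuple of contractible lifts of objects. We call it {\em positive} if the product
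\begin{equation}\label{eq:positive}
\HF^*(P_i,P_j)\otimes\HF^*(P_l,P_i)\longrightarrow\HF^*(P_l,P_j)
\end{equation}
is an isomorphism whenever $i<j\le l$. Subtuples of a positive tuple are positive.

Fix a triangulation of $M$, with an ordering of the vertices of each simplex which is compatible with passing to faces. Lift it to $X$.

\begin{theorem}\label{th:criterion}
Suppose that $\Gamma$ is residually finite, and let $L_1,\dots,L_r$ be objects. Suppose that each vertex $v$ of $X$ can be assigned a contractible lift $P_v$ of one of the $L_i$, such that
\begin{itemize}
\item[(a)] the distance from $v$ to $P_v$ is bounded independently of $v$;
\item[(b)] for each simplex $(v_0<\dots<v_d)$, the tuple $(P_{v_0},\dots,P_{v_d})$ is positive.
\end{itemize}
Then there are connected finite covers $L_i'\to L_i$ whose total $A_\infty$-algebra is smooth.
\end{theorem}

The assignment $v\mapsto P_v$ is not required to be equivariant. To keep track of $\Gamma$, we consider all possible local assignments at once. Let $R$ be the bound in (a). Define a simplicial complex $N$ whose vertices are the pairs $\nu=(v,P)$, where $v$ is a vertex of $X$, and $P$ is a contractible lift of some $L_i$ within distance $R$ of $v$. Simplices of $N$ are tuples which lie over a simplex of $X$ of the same dimension, and whose lifts form a positive tuple. The group $\Gamma$ acts freely on $N$, with finitely many orbits of simplices. The projection $p:N\to X$ is equivariant, and our assumption provides a simplicial section $s:X\to N$.

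For a simplex $\tau$ of $N$ with lifts $(P_0,\dots,P_d)$, set
\[
C_\tau=\CF^*(P_d,P_0)\otimes\CF^*(P_{d-1},P_d)[1]\otimes\cdots\otimes\CF^*(P_0,P_1)[1].
\]
These are Hochschild chains, with the first factor distinguished. The Hochschild differential $b$ composes cyclically consecutive entries, so it maps $C_\tau$ to the sum of the $C_{\tau'}$ over the nonempty faces $\tau'\subset\tau$. We get a complex $C=\bigoplus_\tau C_\tau$ with a $\Gamma$-action, and subcomplexes $C(\sigma)=\bigoplus_{\tau\subset\sigma}C_\tau$. After an overall shift by $n$, which we suppress, there are equivariant chain maps $\OC:C\to C_*(X)$ and $t=\epsilon\circ\OC:C\to\K$.

\begin{lemma}\label{th:acyclic}
For every simplex $\sigma$, the map $t:C(\sigma)\to\K$ is a quasi-isomorphism.
\end{lemma}

\proof Let $\nu_0$ be the first vertex of $\sigma$, with lift $P_0$. Filter $C(\sigma)$ by the number of vertices of $\tau$ other than $\nu_0$. The lowest term is $\CF^*(P_0,P_0)$. The other graded pieces are sums of mapping cones of maps $C_{\tau\cup\{\nu_0\}}\to C_\tau$, where $\tau$ is a nonempty face not containing $\nu_0$. Suppose that the first and last lifts in $\tau$ are $P_j$ and $P_l$. Up to sign, the map is
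\[
\mu^2:\CF^*(P_0,P_j)\otimes\CF^*(P_l,P_0)\longrightarrow\CF^*(P_l,P_j)
\]
tensored with the identity. By \eqref{eq:positive}, its cone is acyclic. Hence $\CF^*(P_0,P_0)\to C(\sigma)$ is a quasi-isomorphism, and \eqref{eq:trace} applies. \qed

Write $C_*(N)$ for simplicial chains. Choose an equivariant, augmentation-preserving homotopy equivalence from simplicial to Morse chains on $X$, and use it to regard $p_*$ as a map $C_*(N)\to C_*(X)$.

\begin{lemma}\label{th:chain-map}
There is an equivariant chain map $z:C_*(N)\to C$ such that $\OC\circ z$ is equivariantly homotopic to $p_*$.
\end{lemma}

\proof We choose $z(\sigma)\in C(\sigma)$ by induction on dimension, for one simplex in each orbit, and extend by equivariance. For a vertex, take a cycle on which $t=1$. If $\sigma$ has positive dimension, then $z(\partial\sigma)$ is a cycle in $C(\sigma)\cap\ker t$. That complex is acyclic by Lemma \ref{th:acyclic}, so it contains an element $z(\sigma)$ with $bz(\sigma)=z(\partial\sigma)$.

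By construction, $\OC\circ z-p_*$ takes values in $\ker\epsilon$, which is acyclic because $X$ is contractible. The same induction constructs an equivariant nullhomotopy. \qed

Since the action on $N$ is free and cocompact, $C_*(N)\otimes_\Gamma E$ is the complex of locally finite chains on $N$. It contains the cycle $s_*[X]$, and $p_*s_*[X]=[X]$. We obtain a cycle
\begin{equation}\label{eq:cycle}
\tilde a=(z\otimes\mathrm{id})(s_*[X])\in C\otimes_\Gamma E,\qquad\text{with}\quad[(\OC\otimes\mathrm{id})(\tilde a)]=[X].
\end{equation}

\section{Finite covers}\label{sec:covers}

The projection of \eqref{eq:cycle} to $M$ need not be a Hochschild cycle. The operations on $X$ count only those discs whose lifts have the prescribed corners, and on $M$ there may be others. We remove the others as follows.

By a {\em word} we mean a basis element of some $C_\tau$, which is a cyclic sequence of chords in $X$. Let $W$ be the set of words occurring in the chains $z(\sigma)$. It consists of finitely many $\Gamma$-orbits. Take $w\in W$, and project its chords to $M$. Let $u$ be a rigid disc contributing either to the Hochschild differential of the projected word, or to its image under $\OC$.

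Consider a boundary arc of $u$ which joins two consecutive inputs. Those inputs are projections of chords $x,x'$ of $w$, where $x$ ends and $x'$ starts on the same lift $P$. The arc is a path in the object underlying $P$. Lift it to $P$, starting at the endpoint of $x$. It ends at $\gamma$ times the starting point of $x'$, for a unique $\gamma\in\Gamma_P$. Call $\gamma$ a {\em defect} of $u$. The disc $u$ lifts to one in $X$, with the given chords of $w$ as inputs, exactly if all its defects are trivial.

Translating $w$ conjugates the defects. By \eqref{eq:finite}, the defects arising from all of $W$ therefore lie in finitely many conjugacy classes. By residual finiteness, there is a normal subgroup $\Gamma'\subset\Gamma$ of finite index containing no nontrivial defect. Let $L_i'\to L_i$ be the connected cover corresponding to the kernel of $\pi_1(L_i)\to\Gamma/\Gamma'$. Let $\A'$ be the total algebra of the $L'_i$, defined with the same perturbation data as for the $L_i$. Its discs are the previous ones, together with lifts of their boundary arcs to the $L_i'$. In particular, they are regular.

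For each vertex $\nu=(v,P)$ of $N$, choose a lift $\pi_\nu:P\to L_i'$ of the covering $P\to L_i$. Since $\Gamma$ acts freely on vertices, we can arrange that $\pi_{\gamma\nu}\circ\gamma=\pi_\nu$. The covering group of $\pi_\nu$ is $\Gamma_P\cap\Gamma'$. These maps project every word to a Hochschild word for $\A'$. Moreover, the distinguished chord in $X$ identifies the module $E$ with the sections of the local system along the projected chord. This defines a linear map
\[
\pi:C\otimes_\Gamma E\longrightarrow \mathit{CC}_*(\A',\A'_E)
\]
to the Hochschild complex.

For $w\in W$, a disc $u$ as above lifts to a disc for $\A'$, with inputs taken from $\pi(w)$, exactly if all its defects lie in $\Gamma'$. By the choice of $\Gamma'$, this happens exactly if $u$ lifts to $X$ with inputs taken from $w$. In that case both lifts are unique. Their outputs, signs and parallel transport maps correspond under $\pi$. Thus, for $w\in W$ and $e\in E$,
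\[
b\,\pi(w\otimes e)=\pi(bw\otimes e),\qquad\OC_E\,\pi(w\otimes e)=\OC(w)\otimes e.
\]
The cycle \eqref{eq:cycle} is a finite sum of such elements. Hence $\pi(\tilde a)$ is a Hochschild cycle whose image under $\OC_E$ is $[X]$. By Proposition \ref{th:descent}, $\A'$ is smooth, which proves Theorem \ref{th:criterion}.

\section{Totally geodesic Lagrangians}\label{sec:geodesic}

We return to a compact arithmetic quotient $M=\Gamma\backslash X$ of a bounded symmetric domain. If a background bundle is used, we assume that it comes from a $G$-equivariant bundle on $X$. The group $\Gamma$ is finitely generated and linear, hence residually finite. Its commensurator is dense in $G$ \cite{borel}.

\begin{theorem}\label{th:geodesic}
Let $L$ be a totally geodesic object of $\F(M)$, with a lift $Y$. Then there is a nonempty finite collection of objects whose total algebra is smooth, and each of which has a lift $gY$ with $g$ in the commensurator of $\Gamma$.
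\end{theorem}

Fix $o\in Y$. The stabilizer of $o$ in $G$ contains a circle acting on $T_oX$ by scalars. For $c=0,\dots,2n$, let $r_c\in G$ be the element which acts by $\exp(-\pi ic/(2n+1))$. The submanifolds $r_cY$ are contractible, and pairwise transverse at $o$.

\begin{lemma}\label{th:local}
There is a bounded open neighbourhood $U\subset G$ of the identity with the following property. Suppose that $P_0,\dots,P_d$ are lifts of objects, and that $P_i=hu_ir_{c_i}Y$ with $h\in G$, $u_i\in U$ and $c_0<\dots<c_d$. Then $(P_0,\dots,P_d)$ is positive.
\end{lemma}

\proof By continuation, the groups and products associated to given lifts can be computed with the standard complex structure and no Hamiltonian term, provided that the intersection points and curves for those lifts are regular. These unperturbed data are $G$-invariant, so in counting curves we may ignore $h$.

For small $U$ and $i\ne j$, the lifts $P_i$ and $P_j$ meet transversally at a point close to $o$. They are totally geodesic in a simply connected manifold of nonpositive curvature, so their intersection is convex and consists of that point alone. Hence $\HF^*(P_i,P_j)$ is one-dimensional. The case $j=l$ of \eqref{eq:positive} follows from the duality in (F1), which pairs $\HF^*(P_i,P_j)$ with $\HF^*(P_j,P_i)$, together with \eqref{eq:trace}.

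For $i<j<l$, we have to count holomorphic triangles whose boundary lies on $P_i,P_j,P_l$ in that cyclic order. By exactness they all have the same area, which depends continuously on $(u_i,u_j,u_l)$. When these three elements are the identity, the area is zero, and the only triangle is the constant map at $o$. Its linearized operator is the sum of $n$ copies of a scalar operator, whose boundary conditions are three lines in $\C$ in clockwise order. The scalar operator has index zero, and so is invertible \cite[Section 11]{seidel08}. Thus the constant triangle is regular.

As $(u_i,u_j,u_l)$ tends to the identity, the area tends to zero, and the monotonicity lemma confines all triangles to a small neighbourhood of $o$. Gromov compactness and the implicit function theorem then show that for small $U$ there is exactly one triangle, which is regular. Hence \eqref{eq:positive} is an isomorphism. \qed

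To prove Theorem \ref{th:geodesic}, choose an open neighbourhood $U'$ of the identity with $U'U'\subset U$. For each $c$, the open sets $\Gamma gr_c^{-1}(U')^{-1}$, with $g$ in the commensurator, cover the compact space $\Gamma\backslash G$. Hence the commensurator has a finite subset $\Xi$ such that
\begin{equation}\label{eq:net}
\Gamma\Xi\cap hU'r_c\ne\emptyset\qquad\text{for all $h\in G$ and all $c$.}
\end{equation}
For $g\in\Xi$, put $L_g=(\Gamma\cap g\Gamma_Yg^{-1})\backslash gY$. This is a closed totally geodesic Lagrangian. It is diffeomorphic to a finite cover of $L$, from which it inherits the structure of an object.

Let $S\subset G$ be the solvable part of an Iwasawa decomposition. It acts simply transitively on $X$. For $x\in X$, write $s_x\in S$ for the element with $s_xo=x$. Since
\[
\mathrm{dist}(o,s_x^{-1}s_yo)=\mathrm{dist}(x,y),
\]
there is a $\delta>0$ such that $s_x^{-1}s_y\in U'$ whenever $\mathrm{dist}(x,y)<\delta$.

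Take a triangulation of $M$ whose lifted simplices have diameter less than $\delta$, and pass to its barycentric subdivision. Each vertex $v$ is the barycentre of a simplex of some dimension $c(v)\in\{0,\dots,2n\}$. Adjacent vertices have different values of $c$, and we order them accordingly. By \eqref{eq:net}, for each vertex $v$ of $X$ there is a $u_v\in U'$ such that
\[
P_v=s_vu_vr_{c(v)}Y
\]
is a lift of one of the $L_g$. Its distance from $v$ is bounded, because $U'$ is bounded. On a simplex with first vertex $v_0$, we can write $P_v=s_{v_0}(s_{v_0}^{-1}s_vu_v)r_{c(v)}Y$, where the term in brackets lies in $U$. By Lemma \ref{th:local}, the resulting tuple is positive. Theorem \ref{th:criterion} now gives Theorem \ref{th:geodesic}.

\section{Hecke correspondences}\label{sec:hecke}

The product $M^-\times M$, with the conjugate complex structure on the first factor, is again a compact arithmetic quotient of a bounded symmetric domain. Let $\B$ be its Fukaya category, with background bundle the pullback of $TM$ from the first factor. The diagonal is a totally geodesic object of $\B$, since $TM\oplus TM$ has a canonical {\em Spin} structure. Products $K\times L$ of objects of $\F(M)$ are objects too, since $TM|K\cong TK\oplus TK$. This is the usual sign convention for correspondences \cite{wehrheim-woodward}.

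An element $(g_1,g_2)\in G\times G$ takes the diagonal of $X$ to the graph of $g_2g_1^{-1}$. Theorem \ref{th:geodesic} and Lemma \ref{th:automatic} therefore yield:

\begin{proposition}\label{th:product}
There are Hecke correspondences $\Lambda_1,\dots,\Lambda_r$, with $r\ge1$, which split-generate $\B$ and whose total algebra is smooth.
\end{proposition}

To pass from $\B$ to $\F(M)$, we use two standard facts about products. They come from the theory of quilted strips \cite{mww}, in the form developed in \cite{ganatra13}, and apply here for the reasons given in Section \ref{sec:fukaya}.
\begin{itemize}
\item[(P1)] Fix $K$ and a finite collection $\A$ in $\F(M)$. The full subcategory of $\B$ with objects $K\times L$, for $L$ in $\A$, is quasi-isomorphic to the tensor product of dg models for $\CF^*(K,K)$ (formed in $M^-$) and $\A$.
\item[(P2)] For the diagonal $\Delta$, there is an isomorphism $\HF^*(K\times L,\Delta)\cong\HF^*(L,K)$, up to a fixed shift. It takes the action of $1_K\otimes a$ to that of $a$, for each morphism $a$ in the second factor.
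\end{itemize}
By (P1), $L\mapsto K\times L$ and $a\mapsto1_K\otimes a$ define a functor $\iota:\A\to\B$. The pullback of the diagonal bimodule of $\B$ is
\begin{equation}\label{eq:pullback}
\iota^*\B\simeq\HF^*(K,K)\otimes_\K\A.
\end{equation}

\begin{lemma}\label{th:representable}
Let $\Lambda$ be a Hecke correspondence, and suppose that $\A$ contains the components of $T_\Lambda K$. Then the left and right Yoneda modules $\Y^l_\Lambda$, $\Y^r_\Lambda$ pull back under $\iota$ to perfect $\A$-modules.
\end{lemma}

\proof The immersion $\Lambda\to M^-\times M$ is the diagonal of $\Lambda^-\times\Lambda$, followed by the covering $p_1\times p_2$. A chord or disc with an endpoint or side on $\Lambda$ lifts uniquely to one with that endpoint or side on the diagonal. Lifting through $p_1\times p_2$, applying (P2) on the manifold $\Lambda$, and projecting by $p_2$, we get
\[
\HF^*(K\times L,\Lambda)=\HF^*(p_1^{*}K\times p_2^{*}L,\Delta)\cong\HF^*(p_2^{*}L,p_1^{*}K)=\HF^*(L,T_\Lambda K).
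\]
All three identifications commute with the action of morphisms in $L$. Hence, up to a shift, the cohomology of $\iota^*\Y^r_\Lambda$ is the module over $H^*(\A)$ represented by $T_\Lambda K$. By the Yoneda lemma, the class corresponding to the unit of $T_\Lambda K$ defines a quasi-isomorphism $\Y^r_{T_\Lambda K}\to\iota^*\Y^r_\Lambda$, up to the same shift. The duality in (F1) gives the analogous description of the cohomology of $\iota^*\Y^l_\Lambda$, and the same argument applies. \qed

We can now prove Theorem \ref{th:main}. The argument reverses the usual resolution of the diagonal by products (see for instance \cite{abouzaid-smith}), in that products are resolved by graphs. Take the $\Lambda_i$ from Proposition \ref{th:product}. Given an object $K$, let $\A$ consist of all components of the $T_{\Lambda_i}K$.

By Proposition \ref{th:product}, the diagonal bimodule of $\B$ lies in the thick subcategory generated by the $\Y^l_{\Lambda_i}\otimes_\K\Y^r_{\Lambda_j}$. By Lemma \ref{th:representable}, its pullback \eqref{eq:pullback} is a perfect $\A$-bimodule. Since $\HF^*(K,K)\ne0$ by (F1), the diagonal bimodule of $\A$ is a summand of that pullback. Hence $\A$ is smooth, and Lemma \ref{th:automatic} gives all the assertions.

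\section{Existence of objects}\label{sec:existence}

It remains to prove Theorem \ref{th:existence}. A closed totally geodesic Lagrangian, once oriented by passing to a double cover if necessary, is balanced, and its lifts are embedded and contractible. This gives (i).

Every compact locally symmetric space of noncompact type contains a closed maximal flat \cite[Section 8]{mostow}. In a polydisc, maximal flats are products of geodesics, hence Lagrangian. A closed flat is finitely covered by a torus, which gives (ii).

In case (iii), diagonalize the form. For a Hermitian form, restrict to the totally real subfield. For a quadratic form, omit one variable with negative coefficient. Either way, we get an arithmetic subgroup of $\mathit{SO}(n,1)$ acting cocompactly on a totally geodesic Lagrangian copy of real hyperbolic $n$-space in $X$. Every closed hyperbolic manifold has a stably parallelizable finite cover \cite{sullivan}, so (i) applies.

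For (iv), the only domain not covered by (ii) is the ball in $\C^2$. There, closed totally geodesic Lagrangians need not exist.

\begin{proposition}\label{th:ball}
Let $X$ be the ball in $\C^2$, and $\Gamma\subset G=\mathit{PU}(2,1)$ any torsion-free cocompact lattice. Then $\F(\Gamma\backslash X)$ is nonempty.
\end{proposition}

Let $Y\subset X$ be a totally geodesic Lagrangian plane, and $H\cong\mathit{PSL}(2,\R)$ the identity component of its stabilizer. We need the following case of \cite[Theorem D]{klm}, which builds on work of Kahn--Markovic \cite{kahn-markovic} and Hamenst\"adt \cite{hamenstadt}. Fix a round metric on $\partial X$.

\begin{theorem}[Kahn--Labourie--Mozes]
For each $\zeta>0$ there are a cocompact lattice $\Gamma_0\subset H$, a homomorphism $\rho:\Gamma_0\to\Gamma$, and a $\rho$-equivariant map $\xi:\partial Y\to\partial X$, with the following property. For every $h\in H$ there is a $g_h\in G$ such that $g_h^{-1}\circ\xi\circ h$ is uniformly $\zeta$-close to the inclusion $\partial Y\to\partial X$.
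\end{theorem}

The last property restates their condition that $\xi$ be a Sullivan map. Their hypotheses hold for the $\mathfrak{sl}_2$-triple of $H$, which is even and has trivial centralizer. The flip assumption holds because reflection of $Y$ in a geodesic extends to a rotation of $X$ about that geodesic. This rotation belongs to the centralizer $\R\times U(1)$ of the translations along the geodesic, which is connected and abelian.

We may take $\Gamma_0$ torsion-free. If $g_h$ works for $h$, then $g_hs$ works for $hs$ when $s\in H$ is near the identity, with $2\zeta$ in place of $\zeta$. We may therefore assume that $h\mapsto g_h$ is measurable and satisfies $g_{\gamma h}=\rho(\gamma)g_h$. All limits below are taken as $\zeta\to0$. We claim that
\begin{equation}\label{eq:cocycle}
g_h^{-1}g_{hs}\longrightarrow s,
\end{equation}
uniformly for $h\in H$ and for $s$ in a compact subset of $H$. Indeed, this element takes a map close to the inclusion of $\partial Y$ to one close to $s|\partial Y$. Since $G$ acts properly on triples of distinct points of $\partial X$, it stays in a compact set. Any limit agrees with $s$ on $\partial Y$, hence on $Y$, and being holomorphic is equal to $s$.

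Call a family of smooth $\rho$-equivariant maps $f:Y\to X$ {\em asymptotically standard} if $g_h^{-1}\circ f\circ h$ converges to the inclusion in $C^\infty_{\mathrm{loc}}$, uniformly in $h$. To construct one, fix a nonnegative bump function $\chi$ on $Y$. Let $f(x)$ be the unique minimum of the strictly convex function
\[
y\longmapsto\int_H\chi(h^{-1}x)\,\mathrm{dist}(y,g_hh^{-1}x)^2\,dh.
\]
The map $f$ is equivariant, and smooth by the implicit function theorem. The map $g_{h_0}^{-1}\circ f\circ h_0$ is given by the same formula, with $g_{h_0}^{-1}g_{h_0h}$ in place of $g_h$. By \eqref{eq:cocycle}, $f$ is asymptotically standard. In particular, for small $\zeta$ it is a totally real immersion, and the $\Gamma_0$-invariant form $\eta_f$ tends to zero uniformly, with all derivatives.

Next we make $f$ balanced. Let $\lambda_x\subset T_{f(x)}X$ be the orthogonal complement of the Lagrangian plane closest to $df(T_xY)$. These Lagrangian planes form a vector bundle $\lambda\to Y$, and the exponential map gives $\Phi:\lambda\to X$. In the ball, every Lagrangian tangent plane is tangent to a totally geodesic Lagrangian, so $\Phi$ takes each fibre to a Lagrangian submanifold. Define a one-form on the total space of $\lambda$ by
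\[
\beta=\int_0^1\iota_{\partial_t}(\hat\Phi^*\omega)\,dt,\qquad\hat\Phi(t,w)=\Phi(tw).
\]
It vanishes on vertical vectors. Hence there is a fibre-preserving map $\psi:\lambda\to T^*Y$ with $V^*\beta=\psi\circ V$ for every section $V$. This map preserves the zero-section. Its vertical derivative there is $w\mapsto\omega(w,df(\cdot))$, which is invertible because $\lambda_x$ is Lagrangian and transverse to $df(T_xY)$.

Since $f$ is asymptotically standard, the inverse function theorem applies with bounds independent of $x$ and $\zeta$. For small $\zeta$, we can therefore solve $\psi\circ V=-\eta_f$ pointwise. The small solution $V$ is equivariant, and tends to zero with all derivatives. The maps $f_t=\Phi(tV)$, for $t\in[0,1]$, are then asymptotically standard, hence totally real. Apply Cartan's formula to their lifts to the circle bundle. Modulo exact forms on $\Gamma_0\backslash Y$, it gives
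\[
\eta_{f_1}\equiv\eta_f+V^*\beta=0.
\]
Thus $f_1$ descends to a balanced Lagrangian immersion of the closed oriented surface $\Gamma_0\backslash Y$.

Finally, we show that $f_1$ is injective. The sectional curvature of $X$ is at most $-\kappa^2$ for some $\kappa>0$. For small $\zeta$, the second fundamental form of $f_1$ has norm less than $\kappa$ everywhere. The induced metric on $Y$ is complete, so any two points are joined by a unit speed geodesic. Its image $c(t)$ in $X$ has geodesic curvature less than $\kappa$. Put $\ell(t)=\mathrm{dist}(c(0),c(t))$. At a critical point with $\ell>0$, Hessian comparison gives $\ell''\ge\kappa-|\nabla_{\dot c}\dot c|>0$. So $\ell$ has no positive local maximum, and $c$ cannot return to its starting point.

It follows that $f_1$ and $\rho$ are injective, and the lifts of $\Gamma_0\backslash Y\to M$ are embedded planes, which are automatically exact. An oriented surface is {\em Spin}, so we have found an object. This proves Proposition \ref{th:ball}, and with it Theorem \ref{th:existence}.

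\end{document}
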